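\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amssymb,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\kbar}{{\bar k}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
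\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{mproblem}[theorem]{Main Problem}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\title{A Halphen theorem for low degree points on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a curve of genus $g$ over a number field with infinitely many points of degree $d$. For the least such $d$, Kadets and Vogt showed that a covering of another curve accounts for infinitely many of these points once $g$ exceeds roughly $3d^2/4$. We describe the sources of degree $d$ points for every $d$ and every $g>d^{3/2}$: with finitely many exceptions, they are pulled back from another curve, or cut out by a family of curves of self-intersection at most $d^2/g$ on a surface. More precisely, for $s(s-1)<d$ we bound the genus of a curve carrying a family of degree $d$ divisors that comes neither from a curve nor from a surface of degree less than $s$. The bound exceeds Halphen's bound for space curves by exactly $d$, and it is attained for all $s\ge3$ and all $d>s(s-1)$.
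\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a \defi{nice} (smooth, projective, geometrically integral) curve of genus $g$ over a number field $k$. Write $\delta(X/k)$ for the set of $d$ such that $X$ has infinitely many closed points of degree $d$, and $\wp(X/k)$ for the union of these sets over all finite extensions of $k$. We study the following problem.

\begin{mproblem}
Describe the geometric constructions that produce infinitely many points of degree $d$ on a curve whose genus is large compared with $d$.
\end{mproblem}

The first construction is a covering. We say that a closed point of $X$ is \defi{pulled back} if it equals $\phi^*y$ for a covering $\phi\colon X\to Y$ of degree at least $2$ and a closed point $y\in Y$. Following Kadets and Vogt, a curve with $\min(\delta(X/k))=d$ is \defi{$d$-minimal} if it has no such covering with $d=\min(\delta(Y/k))\cdot\deg\phi$. Their theorem \cite[Theorem 1.3]{KV} bounds the genus of a $d$-minimal curve by an explicit function asymptotic to $3d^2/4$.

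The second construction is due to Debarre and Fahlaoui \cite{DF}. Their curves lie on the symmetric square of an elliptic curve or on a principally polarized abelian surface, and the points are cut out by a family of curves of self-intersection $1$ or $2$. We show that coverings and surfaces explain all low degree points down to genus $d^{3/2}$, and we find the genus at which each self-intersection number first becomes necessary.

An \defi{abelian family of degree $d$} on $X$ consists of a nonzero abelian variety $A/k$ and an integral divisor $\cD\subset X\times A$, with general fiber $D_a\subset X$ of degree $d$, such that $a\mapsto[D_a]$ embeds $A$ in $\Pic^d_X$. Each point $x\in X$ gives a divisor $\Theta_x=\{a: x\in D_a\}$ on $A$. This defines a morphism
\[\iota\colon X\to P,\qquad x\mapsto\Theta_x,\]
to the variety $P$ of effective divisors on $A$ algebraically equivalent to $\Theta_x$. The ample divisors $H_a=\{\Theta\in P: a\in\Theta\}$ have a common numerical class $H$, and $\iota^*H_a=D_a$. We call the family \defi{primitive} if $\iota$ is birational onto its image. We say that it \defi{lies on a surface of degree $e$} if $\iota(X)$ is contained in an integral, possibly singular, surface $S\subset P_\kbar$ with $H^2\cdot S=e$. In that case the $D_a$ are cut out on $X$ by the curves $H_a\cap S$, which have self-intersection $e$.

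For positive integers $d$ and $s$, write $d=qs-r$ with $0\le r<s$, and set
\[G(d,s)=\frac{d^2}{2s}+\frac{d(s-2)}{2}+1-\frac{r(s-r)(s-1)}{2s}.\]

\begin{theorem}\label{thm:main}
Suppose $X/k$ is a nice curve of genus $g$ with $\min(\delta(X/k))=d\ge2$, and let $s$ be any positive integer with $s(s-1)<d$. Then one of the following holds:
\begin{enumerate}
\item there is a covering $\phi\colon X\to Y$ of degree at least $2$ with $d=\min(\delta(Y/k))\cdot\deg\phi$;
\item all but finitely many degree $d$ points of $X$ belong to finitely many primitive abelian families, each of which lies on a surface of degree less than $s$;
\item $g\le G(d,s)$.
\end{enumerate}
\end{theorem}

For $s=1$ the second case is empty, and we obtain the theorem of Kadets and Vogt with the bound $d(d-1)/2+1$, which they proved under an additional condition $(\dagger)$. As $s$ grows to about $\sqrt d$, the bound falls to about $d^{3/2}$. Theorem \ref{thm:main} rests on the following geometric statement.

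\begin{theorem}\label{thm:geometric}
Suppose $s(s-1)<d$.
\begin{enumerate}
\item If $X$ has a primitive abelian family of degree $d$ that lies on no surface of degree less than $s$, then $g\le G(d,s)$.
\item For every $s\ge3$ and every $d>s(s-1)$, equality occurs in \textup{(1)} over some number field.
\item If $s\ge3$ and $d$ is a sufficiently large multiple of $s$, then there is a curve of genus $G(d,s)$ with $\min(\delta(X/k))=\min(\wp(X/k))=d$ for which the first two cases of Theorem \ref{thm:main} fail.
\end{enumerate}
\end{theorem}

The values $G(d,1)$ and, for even $d$, $G(d,2)$ are the genera of the two series of examples in \cite{DF}. Since Theorem \ref{thm:geometric} does not require $d$ to be minimal, it describes points of any degree.

\begin{corollary}\label{cor:any}
Suppose $X/k$ is a nice curve of genus $g>d^{3/2}$, where $d\ge2$. Then all but finitely many degree $d$ points of $X$ are pulled back or belong to one of finitely many primitive abelian families lying on surfaces of degree at most $d^2/g$.
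\end{corollary}

Surfaces of degree $1$ and $2$ are easy to identify. This extends the classification in \cite[Theorems 1.2 and 1.4]{KV}; we recall the definition of a Debarre--Fahlaoui curve in Section \ref{sec:applications}.

\begin{theorem}\label{thm:low}
Suppose $X/k$ is a nice curve of genus $g$.
\begin{enumerate}
\item If $X$ is $d$-minimal, $d\ge7$ and $g>d(d+3)/6+1$, then either $X$ is birational to a Debarre--Fahlaoui curve, or $g\le d^2/4+1$ and $X$ has a primitive abelian family of degree $d$ on a surface of degree $2$. Such a surface is birationally abelian, bielliptic, or ruled over a curve of genus $1$ or $2$.
\item If $\min(\wp(X/k))=d\in\{6,7\}$, then $X_\kbar$ is a degree $d$ cover of $\PP^1$ or of an elliptic curve, or it is birational to a Debarre--Fahlaoui curve, or $(d,g)=(7,13)$ and, over a finite extension of $k$, it has a primitive abelian family of degree $7$ on a surface of degree $2$.
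\end{enumerate}
\end{theorem}

\subsection{Relation to previous work}
Harris and Silverman \cite{HS} treated quadratic points. Abramovich and Harris \cite{AH} introduced the method of bounding the genus by estimating the growth of the linear systems $|nD_a|$. Kadets and Vogt \cite{KV} developed it through the configuration of the spans of the $D_a$, and classified the curves with $\min\wp\le5$. Van Schaick \cite{vS} has extended that classification to function fields. We also count conditions imposed by $D_a$, but on the subsystems spanned by sums of members of the family. Counting conditions after a general twist is also the point of view of Pareschi and Popa \cite{PP} in their Castelnuovo theory for abelian varieties.

Our model is Halphen's theorem, proved by Gruson and Peskine \cite{GP}: a smooth space curve of degree $d>s(s-1)$ lying on no surface of degree less than $s$ has genus at most $G(d,s)-d$. See \cite{CCD} for curves of large degree in $\PP^n$. Several of our steps are analogues of theorems on polynomial rings. Lemma \ref{lem:restriction} corresponds to results of Eakin--Sathaye \cite{ES} and Green \cite{Green}, Proposition \ref{prop:persistence} to Gotzmann persistence \cite{Gotzmann}, and Lemma \ref{lem:curve} to a theorem of Bigatti, Geramita and Migliore \cite{BGM}. The use of commuting multiplication operators is familiar from the theory of zero-dimensional ideals \cite{Mourrain}. Section \ref{sec:extremal} uses Reider's method \cite{Reider}, in the spirit of Smith and Vogt \cite{SV}.

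The classical proofs do not carry over directly, because the $H_a$ do not form a linear system and may depend on only one parameter. We have no general projections, no uniform position principle, and no version of Laudal's lifting lemma \cite{Laudal}. Instead we construct the surface from the symmetry in $a$ and $b$ of a residue pairing.

\subsection{Structure of the paper}
Section \ref{sec:ML} reduces Theorem \ref{thm:main} to Theorem \ref{thm:geometric}(1). Section \ref{sec:hilbert} develops Hilbert functions on $P$. In Section \ref{sec:plateaus} we show that a plateau in the Hilbert function of $D_a$ produces a curve through $D_a$, and we examine when these curves sweep out a surface of the same degree. Section \ref{sec:bound} proves the genus bound, and Section \ref{sec:extremal} constructs curves attaining it. Section \ref{sec:applications} proves Corollary \ref{cor:any} and Theorem \ref{thm:low}. Section \ref{sec:questions} lists what remains open.

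\subsection{Notation}
We fix an embedding $\kbar\subset\CC$ and argue over $\CC$. Chow varieties are of finite type, so a surface of given degree through $\iota(X)$ exists over $\CC$ if and only if one exists over $\kbar$. When several parameters are called \defi{general}, the tuple is general in the product of the parameter spaces; if countably many conditions are involved, we take it very general. Constructions depending on a general parameter are made at the generic point and spread out. We write $\equiv$ for numerical equivalence and $x_+=\max(x,0)$.

\section{Reduction to abelian families}\label{sec:ML}

Consider an abelian family of degree $d$. Since $\cD$ is integral and dominates both factors, $\Theta_x$ is reduced for general $x$, and the $\Theta_x$ have no common component. They are ample: otherwise they would all be invariant under a nonzero abelian subvariety, and $a\mapsto[D_a]$ would not be injective. Hence $P$ is a projective bundle over a component of $\Pic_A$. Let $\cH\subset P\times A$ be the universal divisor. Its fibers over $A$ are the $H_a$, and it pulls back to $\cD$ under $\iota$.

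\begin{lemma}\label{lem:ML}
Let $d\ge2$. All but finitely many degree $d$ points of $X$ are fibers of degree $d$ maps to $\PP^1$ or belong to one of finitely many abelian families, each containing infinitely many such points. In a family that is not primitive, these points are all pulled back along one covering.
\end{lemma}
\begin{proof}
A degree $d$ point $D$ with $h^0(D)\ge2$ is the polar divisor of a rational function. The remaining points are determined by their classes in $\Pic^d_X(k)$. By Faltings' theorem \cite{Faltings}, each component $A$ of the Zariski closure of the set of these classes is a translate of an abelian subvariety. Suppose $\dim A>0$, and choose a rational origin. The Abel--Jacobi map is an isomorphism over the locus where $h^0=1$, so there is a universal divisor over this open subset of $A$. Its closure $\cD$ is integral, because a dense set of its fibers are integral. This gives the required families.

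Let $Y$ be the normalization of $\iota(X)$, and let $\phi\colon X\to Y$ be the induced map. Then $D_a=\phi^*(H_a|_Y)$, which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:geometric}(1)]
Suppose infinitely many degree $d$ points are pulled back along one covering $\phi\colon X\to Y$. Then $\min(\delta(Y/k))\cdot\deg\phi\le d$, and equality holds by the minimality of $d$. A degree $d$ map to $\PP^1$ also puts us in case (1). So if case (1) fails, the families in Lemma \ref{lem:ML} are primitive and contain all but finitely many degree $d$ points. Apply Theorem \ref{thm:geometric}(1) to each of them.
\end{proof}

\section{Hilbert functions}\label{sec:hilbert}

\subsection{Products of equations}
The morphism $A\to\Pic_P$, $t\mapsto\cO(H_t)$, is a translate of a homomorphism. For $j\in\mathbb Z$ and $T\in A$ put $\cO(j,T)=\cO((j-1)H_0+H_T)$. Then $H_{t_1}+\dots+H_{t_j}$ has class $\cO(j,T)$ for every point of
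\[A^j_T=\{(t_1,\dots,t_j): t_1+\dots+t_j=T\}.\]
Fix a point $\Theta_0\in P$ and rigidify all line bundles there. For $t\notin\Theta_0$, let $\theta_t$ be the equation of $H_t$ with value $1$ at $\Theta_0$. For $j\ge1$ let
\[R_j(T)\subset H^0(P,\cO(j,T))\]
be the span of the \defi{monomials} $\theta_{t_1}\cdots\theta_{t_j}$ with $(t_i)\in A^j_T$. General monomials already span this space. If $\Theta$ is a point of $P$ with values in a finite $\CC$-algebra $B$, then the value of the monomial at $\Theta$ is a $B$-valued rational function on $A^j_T$, and
\begin{equation}\label{eq:divisor}
\dv\big((\theta_{t_1}\cdots\theta_{t_j})(\Theta)\big)=\sum_i p_i^*(\Theta-\Theta_0),
\end{equation}
where the $p_i$ are the projections.

The system $R_j(T)$ is basepoint free for $j\ge2$. It is very ample for $j\ge3$. Indeed, for any $t\in A$ the other coordinates of a general point of $p_1^{-1}(t)$ are general, so \eqref{eq:divisor} determines $\Theta$ near $t$; the associated map is thus a proper monomorphism. In particular $H$ is ample. Degrees of subvarieties of $P$ are taken with respect to $H$.

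\begin{definition}
A \defi{quotient of $R$} is a collection of quotients $Q_j(T)$ of $R_j(T)$, for $j\ge1$, forming a vector bundle over a dense open set of $T$ for each $j$, and compatible with multiplication by the $\theta_t$. We omit $T$ when it is general. Thus $\theta_cQ_{j-1}\subset Q_j$ denotes the image of $Q_{j-1}(T-c)$ in $Q_j(T)$.

For a closed subscheme $Z\subset P$, let $V_j(Z)$ be the image of $R_j(T)$ in $H^0(Z,\cO(j,T))$. The \defi{Hilbert function} of $Z$ is $h_Z(j)=\dim V_j(Z)$.
\end{definition}

A general $\theta_t$ is a nonzerodivisor on $Z$, so $h_Z$ is nondecreasing. Since $R_3(T)$ is very ample, Serre vanishing and semicontinuity give
\begin{equation}\label{eq:serre}
V_j(Z)=H^0(Z,\cO(j,T))\quad\text{for all large $j$ divisible by $3$ and general $T$.}
\end{equation}

\subsection{Restriction to general divisors}

\begin{lemma}\label{lem:restriction}
Let $Q$ be a quotient of $R$ and let $j\ge2$. If $Q_j\ne\theta_{c_1}Q_{j-1}+\dots+\theta_{c_\nu}Q_{j-1}$ for general $c_1,\dots,c_\nu$, then $\dim Q_j\ge\binom{j-1+\nu}{\nu}$.
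\end{lemma}
\begin{proof}
Fix a general $T$. Choose a nonzero functional $\lambda_c$ on $Q_j(T)$ that depends rationally on $c\in A^\nu$ and kills the multiples of each $\theta_{c_i}$. Take $j-1+\nu$ general points $t_i\in A$. For a set $I$ of $\nu$ indices, let $\lambda_I$ be the functional attached to $(t_i)_{i\in I}$. Let $M_I\in Q_j(T)$ be the monomial whose first $j-1$ factors are the $\theta_{t_i}$ with $i\notin I$.

If $I\ne I'$, then $M_{I'}$ has a factor $\theta_{t_i}$ with $i\in I$, so $\lambda_I(M_{I'})=0$. On the other hand $M_I$ is a general monomial chosen independently of $\lambda_I$, so $\lambda_I(M_I)\ne0$. The $M_I$ are therefore linearly independent.
\end{proof}

\begin{corollary}\label{cor:macaulay}
Let $j\ge2$ and let $c$ be general.
\begin{enumerate}
\item If $\dim Q_j<j$, then $Q_i=\theta_cQ_{i-1}$ for all $i\ge j$.
\item If $Z$ is finite and $h_Z(j-1)<\len Z$, then $V_j(Z)\ne\theta_cV_{j-1}(Z)$.
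\item For every $Z$ we have $h_Z(j)\ge\min(j,\len Z)$, where the length is infinite if $\dim Z>0$.
\end{enumerate}
\end{corollary}
\begin{proof}
Since $Q_{i+1}$ is spanned by the $\theta_tQ_i$ for general $t$, an equality $Q_j=\theta_cQ_{j-1}$ persists in all higher degrees. Thus (1) follows from Lemma \ref{lem:restriction} with $\nu=1$, and (2) follows from \eqref{eq:serre}. Together they give (3) for finite $Z$, and the general case follows by passing to finite subschemes.
\end{proof}

\subsection{Persistence}

\begin{proposition}\label{prop:persistence}
Let $Q$ be a quotient of $R$ with $0<\dim Q_n=\dim Q_{n+1}=\kappa<n$. Then there is a subscheme $Z\subset P$ of length $\kappa$ such that $Q_{n+1}=V_{n+1}(Z)$ as quotients of $R_{n+1}$.
\end{proposition}
\begin{proof}
We first construct the coordinate ring of $Z$. By Corollary \ref{cor:macaulay}, multiplication by a general $\theta_u$ is a surjection $Q_{n-1}\to Q_n$ and an isomorphism $\mu_u\colon Q_n\to Q_{n+1}$. Fix a general $c$ and put $\tau_u=\mu_c^{-1}\mu_u$. This is a birational automorphism of the vector bundle $Q_n$, covering translation by $u-c$. For $y\in Q_{n-1}$ we have
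\[\tau_u(\theta_cy)=\theta_uy,\qquad \tau_v\tau_u(\theta_cy)=\mu_c^{-1}(\theta_u\theta_vy).\]
Hence the $\tau_u$ generate a commutative group. Let $B$ be the $\CC$-span of the elements of this group that cover the identity. It is a commutative algebra of $\CC(A)$-linear endomorphisms of the generic fiber of $Q_n$.

The algebra $B\otimes_\CC\CC(A)$ acts faithfully. Otherwise, take a shortest relation $\sum f_i\beta_i=0$ with $f_1=1$ and with the $\beta_i\in B$ independent over $\CC$. Conjugation by $\tau_u$ fixes the $\beta_i$ and translates the $f_i$. By minimality the $f_i$ are translation invariant, hence constant, a contradiction. In particular $B$ is finite-dimensional, and it acts on $Q_n(T)$ for general $T$.

For general $T$ and general $t,t'\in A^n_T$, the element $\prod_i\tau_{t_i'}\tau_{t_i}^{-1}$ of $B$ takes $\prod\theta_{t_i}$ to $\prod\theta_{t_i'}$ by replacing one factor at a time. (Each operator is applied over a general point, because $n\ge2$.) So a general monomial generates $Q_n(T)$ over $B$. A faithful cyclic module is free of rank one, and therefore $\dim B=\kappa$. Transport the module structure to $Q_{n+1}$ by $\mu_c$; then every $\mu_u$ is $B$-linear.

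We next construct a morphism $\Spec B\to P$. Choose rational generators of $Q_n$ and $Q_{n+1}$ over $B$. The monomials of degrees $n+1$ and $n$ become symmetric rational functions $\Phi$ and $\Psi$ with values in $B^\times$, the map $\mu_u$ on $Q_n(T)$ becomes a function $\mu(u,T)$, and
\begin{equation}\label{eq:factor}
\Phi(t_0,\dots,t_n)=\mu(t_0,t_1+\dots+t_n)\,\Psi(t_1,\dots,t_n).
\end{equation}
Given $u,u'\in A^n$, change the first coordinate of $u$ to obtain $u''$ with the same sum as $u'$. Then
\[\frac{\Phi(t,u)}{\Phi(t,u')}=\frac{\mu(u_1,t+u_2+\dots+u_n)}{\mu(u_1'',t+u_2+\dots+u_n)}\cdot\frac{\Psi(u'')}{\Psi(u')}.\]
For \emph{every} $t\in A$, the right side is regular and invertible at $(t,u,u')$ when $u,u'$ are general. So the germ at $t$ of $\dv\Phi(\cdot,u)$ does not depend on the general point $u$. These germs define a Cartier divisor $\Delta$ on $A\times\Spec B$. By symmetry, $\dv\Phi=\sum p_i^*\Delta$ near a general point of every fiber of every $p_i$.

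Let $W\subset A^{n+1}$ be a prime divisor along which $\Phi$ is not a regular unit, and write $T=\sum t_i$. By \eqref{eq:factor} and symmetry, for each $i$ the divisor $W$ is either pulled back by $(t_i,T)$ or invariant under translation of $t_i$. If the first alternative holds for two indices, then $W$ is pulled back by $T$, since $n+1\ge3$. Otherwise $W$ is pulled back by some $p_i$. Consequently $\dv\Phi=\sum p_i^*\Delta$ on $A^{n+1}_T$ for general $T$.

On $A^{n+1}_T$ the function $\Phi$ is the image of the monomial under the linear map $R_{n+1}(T)\to Q_{n+1}(T)=B$. Its poles are thus bounded by $\sum p_i^*\Theta_0$, so $\Theta=\Delta+\Theta_0$ is an effective relative divisor. Restricting the principal divisor $\sum p_i^*\Delta$ to a general slice on which only two coordinates vary gives $2\Delta\equiv0$. Hence $\Theta$ is a $B$-point of $P$. By \eqref{eq:divisor}, evaluation at $\Theta$ agrees with $R_{n+1}(T)\to B$ up to a unit of $B$. This map is surjective, so $\Spec B\to P$ is a closed immersion. Its image is $Z$.
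\end{proof}

\section{Plateaus and surfaces}\label{sec:plateaus}

\begin{setup}\label{setup}
Let $X$ have genus $g\ge2$ and carry a primitive abelian family of degree $d$ that lies on no surface of degree less than $s$. Let $a\in A(\CC)$ be generic over $k$, and identify $D=D_a$ with its image in $P$, a set of $d$ points. Put $h=h_D$, $h(0)=0$, and $w(j)=h(j)-h(j-1)$. A \defi{plateau of height $\kappa$} is an integer $n$ such that
\[0<w(n)=w(n+1)=\kappa<\min(n,s).\]
\end{setup}

We have $w(1)=1$ and $\sum w(j)=d$. For general $b$, the quotient $Q^b=V(D)/\theta_bV(D)$ has $\dim Q^b_j=w(j)$. Corollary \ref{cor:macaulay} gives
\begin{equation}\label{eq:monotone}
w(j)<j\quad\Longrightarrow\quad w(j)\ge w(j+1)\ge w(j+2)\ge\cdots.
\end{equation}

\subsection{Residues}
Write $h^i(X,j)=h^i(X,\iota^*\cO(j,T))$ for general $T$, and let $\ell(j)=h^1(X,j-1)-h^1(X,j)$ for $j\ge1$. A nontrivial line bundle of degree zero has $h^1=g-1$, so Riemann--Roch gives
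\begin{equation}\label{eq:genus}
g-1=\sum_{j\ge1}\ell(j),\qquad h^0(X,J)=\sum_{j=1}^J(d-\ell(j)).
\end{equation}
Let $m$ be the largest integer with $\ell(m-1)>0$.

For general $T$, a section $\omega$ of $K_X\otimes\iota^*\cO(j-1,T)^{-1}$ defines a functional
\[\lambda_\omega(F)=\sum_{x\in D}\Res_x\frac{F\omega}{\theta_a}\]
on $H^0(D,\cO(j,T+a))$. These functionals form a space of dimension $\ell(j)$, and they vanish on $V_j(D)$ by the residue theorem. Hence
\begin{equation}\label{eq:basic}
\ell(j)\le d-h(j).
\end{equation}
For any functional $\lambda$ on $D$ that vanishes on $V_j(D)$, the rule $F\mapsto\lambda(F/\theta_b)$ defines a functional $\lambda/\theta_b$ on $Q^b_{j+1}$. View $\psi_{a,b}=\lambda_\omega/\theta_b$ as a functional on $R_{j+1}(T+a+b)$. The residue theorem applied to $F\omega/\theta_a\theta_b$ gives
\begin{equation}\label{eq:symmetry}
\psi_{a,b}=-\psi_{b,a}.
\end{equation}

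\subsection{The curve attached to a plateau}
Fix a plateau $n$ of height $\kappa$. The elements of $R_{n+1}(T)$ that vanish on $D$ form a subbundle over a dense open set of $T$. Let $Y=Y_a\subset P$ be their common zero scheme, which does not change if we shrink the open set. We have $D\subset Y\subset H_a$. Put $Z_{a,b}=Y_a\cap H_b$.

\begin{lemma}\label{lem:curve}
The scheme $Y$ has dimension $1$ and degree $\kappa$. For general $b$ and $T$:
\begin{enumerate}
\item $V_j(Y)/\theta_bV_{j-1}(Y)=H^0(Z_{a,b},\cO(j,T))$ for $j\ge n$;
\item $V_j(Y)=H^0(Y,\cO(j,T))$ and $H^1(Y,\cO(j,T))=0$ for $j\ge n-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
An equation of $D$ of degree $j\le n$ vanishes on $Y$ after multiplication by a general monomial, which is a nonzerodivisor. So $V_j(Y)=V_j(D)$ for $j\le n+1$. It follows that $h_{Z_{a,b}}(n)\le\kappa<n$, and $\len Z_{a,b}\le\kappa$ by Corollary \ref{cor:macaulay}(3). Proposition \ref{prop:persistence}, applied to $Q^b$, gives a subscheme of length $\kappa$ contained in $Y$ and in $H_b$. Thus $\len Z_{a,b}=\kappa$, which proves the first assertion.

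By Corollary \ref{cor:macaulay}, the left side of (1) has dimension at most $\kappa$ and surjects onto the right side. This proves (1). The restriction sequence for $Z_{a,b}\subset Y$ now shows, for $j\ge n$, that $H^1$ in degree $j-1$ injects into $H^1$ in degree $j$. It also shows that $h^0$ and $h_Y$ both increase by $\kappa$ from degree $j-1$ to degree $j$. Descending induction from \eqref{eq:serre} proves (2).
\end{proof}

A functional on the sections of a line bundle on a finite scheme is a sum of local components. Its \defi{support} is the set of points whose component is nonzero.

\begin{lemma}\label{lem:support}
Let $j\ge n-1$, let $M=\cO(j,T)|_Y$ with $T$ general, and let $\lambda\ne0$ be a functional on $H^0(M|_D)$ that vanishes on $V_j(D)$. There is a union $C_\lambda$ of one-dimensional components of $Y$ that contains the support of $\lambda$ and has the following property: for general $b$, the functional $\lambda/\theta_b$ on $H^0(M(H_b)|_{Z_{a,b}})$ has support $C_\lambda\cap H_b$.
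\end{lemma}
\begin{proof}
Let $\cI_D\subset\cO_Y$ be the ideal of $D$. Let $\omega_Y$ be the dualizing sheaf, so that $H^1(\cF)^\vee=\Hom(\cF,\omega_Y)$ for every coherent sheaf $\cF$ \cite[III.7.5]{Hartshorne}. It has no nonzero subsheaf of finite support. By Lemma \ref{lem:curve}, $H^1(\cI_DM)=H^0(M|_D)/V_j(D)$. So $\lambda$ corresponds to a nonzero map $\eta\colon\cI_DM\to\omega_Y$. Let $C_\lambda$ be the support of its image. If $x\in D$ is not on $C_\lambda$, then $\eta$ extends to $\cI_{D-x}M$, which means that $x$ is not in the support of $\lambda$.

Choose $b$ so that $\theta_b$ is a unit along $D$ and a nonzerodivisor on $\cO_Y$ and on the cokernel of $\eta$. Up to sign, $\lambda/\theta_b$ is the composition of $\lambda$ with the connecting map of
\[0\to\cI_DM\xrightarrow{\theta_b}\cI_DM(H_b)\to M(H_b)|_{Z_{a,b}}\to0.\]
Its component at $z\in Z_{a,b}$ therefore vanishes if and only if $\eta$ extends to $\cI_DM(H_b)$ near $z$. After trivializing $M$, this says that the germ $\eta_z\in\omega_{Y,z}$ equals $\theta_b\eta'$ for some $\eta'$. By the choice of $b$, such an $\eta'$ is a multiple of $\eta_z$, and then $\eta_z=0$ by Nakayama's lemma. So the component vanishes exactly when $z\notin C_\lambda$.
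\end{proof}

\begin{corollary}\label{cor:linear}
If there is a plateau of height $\kappa$, then $h(j)\le(j+1)\kappa$ for all $j\ge1$.
\end{corollary}
\begin{proof}
Since $h(n)<d$, Lemma \ref{lem:support} applies with $j=n$. Thus $D$ meets the reduced curve $C$ formed by the one-dimensional components of $Y$. The automorphisms of $\CC$ over $k(a)$ preserve $C$, and they permute $D$ transitively because $\cD$ is integral. Hence $D\subset C$. On an integral curve of degree $e\ge1$ we have $h^0(\cO(j,T))\le je+1\le(j+1)e$. Summing over the components of $C$ gives the result.
\end{proof}

\subsection{Lifting curves to surfaces}

\begin{lemma}\label{lem:lifting}
Let $C_a$, for general $a$, be an algebraic family of reduced curves of degree at most $\kappa$ with $D_a\subset C_a\subset H_a$. Suppose that $C_a\cap H_b=C_b\cap H_a$ as sets for general $(a,b)$. Then $\iota(X)$ lies on a surface of degree at most $\kappa$.
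\end{lemma}
\begin{proof}
Choose a dense open set $U\subset A$ such that the hypotheses hold for each $a\in U$ and general $b$. We first note that
\begin{equation}\label{eq:component}
\text{if $a,b\in U$ and a component $\Gamma$ of $C_a$ lies in $H_b$, then $\Gamma\subset C_b$.}
\end{equation}
Indeed, $\Gamma\cap H_c\subset C_c\cap H_b\subset C_b$ for general $c$, and these points are dense in $\Gamma$.

Let $\cC\subset P\times A$ be the closure of the family. Choose a component $\cC_0$ that contains the image of a geometric component of $\cD$. Its image $S\subset P$ is irreducible and contains $\iota(X)$. Consider
\[W=\{(z,a,b): (z,a)\in\cC_0,\ z\in H_b\}.\]
It is flat over $\cC_0$, so each component $W'$ of $W$ dominates $\cC_0$. Each $W'$ also dominates the last factor $A$, since the $\Theta_x$ have no common component.

We claim that $(z,b)\in\cC$ on $W'$. If $W'$ dominates $A\times A$, this is the hypothesis. If not, its general nonempty fibers over $A\times A$ are unions of components of $C_a$ lying in $H_b$, and \eqref{eq:component} applies. It follows that $S\cap H_b\subset C_b$ for general $b$, so $\dim S\le2$. Since $S$ contains $\iota(X)$ as well as a curve in a general $H_a$, it is a surface. The divisor on $A$ given by a general point of $S$ is reduced, because this is true on $\iota(X)$. So $\cH|_S$ is generically reduced, and $S\cdot H_b$ is a reduced cycle for general $b$. Hence $H^2\cdot S\le\deg C_b\le\kappa$.
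\end{proof}

In Setup \ref{setup} this surface does not exist. The next proposition turns that failure into inequalities.

\begin{proposition}\label{prop:early}
In Setup \ref{setup}, suppose $n\le m$ is a plateau of height $\kappa$. Then:
\begin{enumerate}
\item $m\le2\kappa-1$;
\item $\sum_{j=1}^J(d-\ell(j))\ge\binom{J+2}{3}$ for $1\le J\le n+1$;
\item $\ell(j)\le\sum_{i>j}\min(w(i),2\kappa-1-j)$ for $n\le j<m$.
\end{enumerate}
\end{proposition}
\begin{proof}
For general $(a,b)$ let $Z$ be the scheme-theoretic union of $Z_{a,b}$ and $Z_{b,a}$. We claim that $h_Z(m)<\len Z$. Suppose not. Fix a general $T$ and a nonzero section $\omega$ of $K_X\otimes\iota^*\cO(m-2,T)^{-1}$. For general $a$ the support of $\lambda_\omega$ is all of $D_a$; let $C_a\supset D_a$ be the curve given by Lemma \ref{lem:support}. Since $R_m$ surjects onto the sections on $Z$, the functional $\psi_{a,b}$ has a well-defined support in $Z$. By \eqref{eq:symmetry}, this support equals both $C_a\cap H_b$ and $C_b\cap H_a$. Lemma \ref{lem:lifting} then gives a surface of degree at most $\kappa<s$, a contradiction.

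By the claim and Corollary \ref{cor:macaulay}(3),
\begin{equation}\label{eq:dependent}
j\le h_Z(j)<\len Z\le2\kappa\qquad(1\le j\le m).
\end{equation}
This proves (1). Next let $2\le J\le n+1$. An equation of $\iota(X)$ of degree $J$ vanishes on $Y_a$ and on $Y_b$, so $V_J(Z)$ is a quotient of $V_J(\iota(X))$ in which the multiples of $\theta_a$ and $\theta_b$ vanish. By \eqref{eq:dependent} and Corollary \ref{cor:macaulay}(2), it is still nonzero modulo a general $\theta_c$. Lemma \ref{lem:restriction} with $\nu=3$ gives $h^0(X,J)\ge\binom{J+2}{3}$. This is also clear for $J=1$, so (2) follows from \eqref{eq:genus}.

For (3), let $\Lambda$ be the $\ell(j)$-dimensional space of the $\lambda_\omega$. By Lemma \ref{lem:curve}(1) and \eqref{eq:symmetry}, the functionals $\lambda_\omega/\theta_b$ lie in both $V_{j+1}(Z_{a,b})^\vee$ and $V_{j+1}(Z_{b,a})^\vee$. They therefore span a space of dimension at most
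\[2\kappa-h_Z(j+1)\le2\kappa-1-j.\]
Choose general points $b_1,b_2,\dots$, and let $\Lambda_i$ consist of those $\lambda\in\Lambda$ for which $\lambda/(\theta_{b_1}\cdots\theta_{b_i})$ vanishes on $V_{j+i}(D)$. This is a decreasing filtration with $\Lambda_0=\Lambda$ and $\Lambda_i=0$ for large $i$. The quotient $\Lambda_{i-1}/\Lambda_i$ embeds in $(Q^{b_i}_{j+i})^\vee$. By Corollary \ref{cor:macaulay}(1), precomposition with multiplication by $\theta_{b_1}\cdots\theta_{b_{i-1}}$ embeds the latter in $(Q^{b_i}_{j+1})^\vee$, and the composite sends $\lambda$ to $\lambda/\theta_{b_i}$. Hence $\dim\Lambda_{i-1}/\Lambda_i\le\min(w(j+i),2\kappa-1-j)$. Sum over $i$.
\end{proof}

\section{The genus bound}\label{sec:bound}

We now prove Theorem \ref{thm:geometric}(1). We may assume $g\ge2$, so that we are in Setup \ref{setup}. What remains is a numerical comparison of $w$ with an extremal sequence.

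A \defi{cell} is a pair of integers $(i,y)$ with $1\le y\le\min(i,s)$. It lies in column $i$ and on diagonal $i+y$. Order the cells by diagonal, and within a diagonal by column. Let $\cT$ consist of the first $d$ cells, and let $\tau$ be the diagonal of the last of them. Write $w^*(j)$ for the number of cells of $\cT$ in column $j$, and put $h^*(j)=\sum_{i\le j}w^*(i)\le\binom{j+1}2$.

The cells on diagonals at most $t$ have mean column $t/2$, as one sees for each fixed $y$. Since $d=qs-r$ with $q\ge s$, the set $\cT$ consists of the $qs$ cells on diagonals at most $q+s$ with the last $r$ removed. Therefore
\begin{equation}\label{eq:extremal}
\sum_{j\ge1}(d-h^*(j))=\sum_{(i,y)\in\cT}(i-1)=\frac{(qs-2r)(q+s-2)+r(r-1)}2=G(d,s)-1.
\end{equation}
By \eqref{eq:genus} we must show that $\sum\ell(j)$ is at most this number. We use two consequences of \eqref{eq:monotone}, valid for $i\le i'$:
\begin{align}
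w(i)&\ge\min(i,w(i')),\label{eq:lower1}\\
w(i)&\ge\min(i,s,w(i')+i'-i)\quad\text{if $w(i')>0$ and $[i,i')$ contains no plateau.}\label{eq:lower2}
\end{align}
Call a plateau $n$ \defi{early} if $n\le m$, and \defi{late} otherwise.

\medskip\noindent
\textbf{Case 1: there is no plateau.}
By \eqref{eq:basic} it suffices to show that $h\ge h^*$. Suppose $j$ is the least index with $h(j)<h^*(j)$. Then $w(j)<w^*(j)\le\min(j,s)$, so $w$ decreases strictly from $j$ until it vanishes. Thus
\[w(j+i)\le(w^*(j)-1-i)_+\le w^*(j+i)\qquad(i\ge0).\]
This gives $\sum w<\sum w^*$, although both sums equal $d$.

\medskip\noindent
\textbf{Case 2: there are plateaus, and all are early.}
Let $n$ be the last plateau and $\kappa$ its height. Proposition \ref{prop:early}(2) gives $\sum_{j\le n+1}\ell(j)\le\sum_{j\le n+1}(d-h^*(j))$. It suffices to prove $\ell(j)\le d-h^*(j)$ for $n+1<j<m$. Put $y_0=2\kappa-1-j$, so that $1\le y_0<\kappa$, and let
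\[\cW=\{(i,y):1\le y\le w(i)\},\qquad \cE=\{(i,y)\in\cW: i>j,\ y\le y_0\}.\]
Then $\#\cW=d$, and $\ell(j)\le\#\cE$ by Proposition \ref{prop:early}(3). If $\cE\subset\cT$ we are done. Otherwise $\cE$ contains a cell $(i_1,y_1)$ with $i_1+y_1\ge\tau$. By \eqref{eq:lower1} and \eqref{eq:lower2},
\[w(i)\ge\min(i,\kappa,\tau-i)\qquad(i\le i_1).\]
We compare $\cW\smallsetminus\cE$ with the cells of $\cT$ in columns at most $j$, one diagonal $t\le\tau$ at a time. If $t\le2\kappa$, all of those cells belong to $\cW\smallsetminus\cE$. If $t>2\kappa$, there are at most $j-\kappa$ of them, while $\cW\smallsetminus\cE$ contains the $j-\kappa+1$ cells $(t-y,y)$ with $y_0<y\le\kappa$. Hence $h^*(j)\le d-\#\cE$, as required.

\medskip
In the remaining cases there is a late plateau. Put $N=\sum_{j=1}^{m-1}(d-\ell(j))$. Since $\ell(j)=0$ for $j\ge m$, our goal is equivalent to
\begin{equation}\label{eq:goal}
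N\ge\sum_{(i,y)\in\cT}(m-i).
\end{equation}
The right side is at most $\sum_{j<m}h^*(j)\le\binom{m+1}3$. Let $c=w(m+1)$. If $c>m$, then \eqref{eq:basic} and \eqref{eq:lower1} give $N\ge\binom{m+1}3$. So assume $c\le m$. By \eqref{eq:monotone}, $c$ is at least the height of a late plateau. Thus $c>0$, and Corollary \ref{cor:linear} gives
\begin{equation}\label{eq:area}
h(j)\le(j+1)c\qquad(j\ge1).
\end{equation}

\medskip\noindent
\textbf{Case 3: all plateaus are late.}
Put $\sigma=m+1+c$. By \eqref{eq:lower2}, $w(i)\ge\min(i,s,\sigma-i)$ for $i\le m+1$. Let $\alpha_t$ and $\beta_t$ be the sums of $(m-i)_+$ and of $(i-m)_+$ over all cells on diagonal $t$. Then
\[N\ge\sum_{j<m}h(j)\ge\sum_{t\le\sigma}\alpha_t,\qquad \sum_{\cT}(m-i)\le\sum_{t\le\tau}\alpha_t-\sum_{t<\tau}\beta_t.\]
So it suffices to show that $\alpha_{t+1}\le\beta_t$ for $t\ge\sigma$. Diagonal $t$ occupies the columns from $i_t=\max(\lceil t/2\rceil,t-s)$ to $t-1$. If $i_{\sigma+1}<m-c$, then $s>2c+2$ and $m>3c+2$. In that case $w(i)\ge i$ for $i\le2c+1$, so $h(2c+1)\ge(2c+1)(c+1)$, contrary to \eqref{eq:area}. Hence $\alpha_{t+1}\le\binom{c+1}2$ for $t\ge\sigma$. If $\alpha_{t+1}>0$, then diagonal $t$ meets all of the columns $m+1,\dots,m+c$, so $\beta_t\ge\binom{c+1}2$. This proves \eqref{eq:goal}.

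\medskip\noindent
\textbf{Case 4: there are both early and late plateaus.}
Let $n$ be the last early plateau, let $\kappa$ be its height, and put $e=n+1$. If $e\ge m-1$, then Proposition \ref{prop:early}(2) gives $N\ge\binom{m+1}3$. So assume $e\le m-2$. We will show that
\begin{equation}\label{eq:sandwich}
N\ge\binom{m+1}3-\frac{(m-2)^3}{54}\ge\sum_\cT(m-i).
\end{equation}

Put $x=e-\kappa\ge2$, $u=m+1-e\ge3$ and $v=\kappa-c$. We have $w(i)\ge\min(i,\kappa)$ for $i\le e$. On $[e,m+1]$ the function $w$ decreases strictly, so there $w(i)\ge c+m+1-i$; in particular $v\ge u$. Substituting these bounds into $h(m+1)\le(m+2)c$ gives $2(e+1)v+u(u-1)\le\kappa(\kappa+1)$. Since $e+1=m+2-u>\kappa+1$ and $v\ge u$, it follows that
\begin{equation}\label{eq:v}
v\le\kappa/2,\qquad v(2m+3-v)\le\kappa(\kappa+1).
\end{equation}
In particular $\kappa\ge6$ and $m=\kappa+x+u-1\ge10$.

Now use Proposition \ref{prop:early}(2) for $j\le e$, and \eqref{eq:basic} with the same bounds on $w$ for $j=e+t$. We get
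\begin{align*}
\binom{m+1}3-N&\le\sum_{t=1}^{u-2}\left(\binom{x+1}2+t(x+v-u)+t(t+1)\right)\\
&=\frac{u-2}2\Big(x(x+u)+(u-1)\big(v-\tfrac u3\big)\Big)\\
&\le\frac{v-2}2\big(x(x+u)+(u-1)^2\big)\le\frac{(v-2)(m-\kappa)^2}2,
\end{align*}
where the third line uses $(u-2)(v-1)\le(u-1)(v-2)$. By \eqref{eq:v} and $m\le2\kappa-1$,
\[(v-2)(2m-2-v)\le\frac{\kappa-4}{\kappa}\cdot\frac{\kappa}{\kappa+1}\cdot v(2m+3-v)\le(\kappa-2)^2.\]
Thus $\beta=(v-2)/(m-2)$ and $\gamma=(m-\kappa)/(m-2)$ satisfy $\beta(2-\beta)\le(1-\gamma)^2$ and $\beta\le(1-\gamma)/2$. Consequently
\[\beta\gamma^2\le\frac{2\gamma^2(1-\gamma)^2}{3+\gamma}\le\frac1{27}.\]
For the last step, use $\gamma(1-\gamma)\le1/4$ when $\gamma\ge3/8$, and $\gamma(1-\gamma)\le15/64$ when $0\le\gamma\le3/8$. This proves the first inequality in \eqref{eq:sandwich}.

For the second, put $z=(\tau-1)/2$. The diagonals before $\tau$ contain at most $z^2$ cells, with mean column $z$, and the cells on diagonal $\tau$ have $i\ge z+1/2$. If $z\ge m$, then $\sum_\cT(m-i)\le0$. Otherwise write $z=2m/3-\epsilon$, where $\epsilon\le2m/3$. Then
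\begin{align*}
\sum_\cT(m-i)\le z^2(m-z)+\frac{(m-z)^2}2
&\le\frac{4m^3}{27}+\frac{m^2}{18}+\frac{m\epsilon}3-\Big(\frac m3-\frac12\Big)\epsilon^2\\
&\le\frac{4m^3}{27}+\frac{m^2}{18}+\frac{m^2}{12m-18}.
\end{align*}
For $m\ge10$ the last term is at most $m/10$, and the total is at most $(8m^3+6m^2-21m+8)/54$. This is the middle term of \eqref{eq:sandwich}. The proof of Theorem \ref{thm:geometric}(1), and hence of Theorem \ref{thm:main}, is complete.\qed

\section{Extremal curves}\label{sec:extremal}

Let $E$ be an elliptic curve over $\Qbar$ and let $P=\Sym^3E$. The sum map makes $P$ a $\PP^2$-bundle over $E$; let $F$ be the class of a fiber. The N\'eron--Severi group is generated by $H$ and $F$, with
\[H^3=H^2F=1,\qquad F^2=0,\qquad K_P\equiv-3H+F.\]
Each line bundle of class $H$ is $\cO(H_t)$ for a unique $t\in E$, and has only one section up to scaling. Each $H_t$ is isomorphic to $\Sym^2E$, and $\cH\simeq E\times\Sym^2E$ is a triple cover of $P$. By Section \ref{sec:hilbert}, line bundles of class $jH$ are basepoint free for $j\ge2$ and very ample for $j\ge3$.

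\begin{proof}[Proof of Theorem \ref{thm:geometric}(2)]
As for space curves, we link to a ``plane'' curve of degree $r$. Choose general sections $f,f'$ of general line bundles of classes $rH$ and $(s-r)H$, taking $f=1$ if $r=0$. They cut out smooth transverse curves $\Gamma,\Gamma'$ on $H_0$. Let $\theta$ be an equation of $H_0$, and let $S$ be the surface $ff'+\theta f''=0$, where $f''$ is a general section of the appropriate bundle of class $(s-1)H$. It is smooth away from $H_0$ by Bertini's theorem. It is smooth along $H_0$ because $f''$ does not vanish on $\Gamma\cap\Gamma'$. On $S$ we have
\[H^2=HF=s,\quad H\Gamma=F\Gamma=r,\quad K_S\equiv(s-3)H+F,\quad \Gamma(\Gamma+K_S)=r(r-1),\]
the last equality by adjunction on $H_0$.

Let $X$ be a general member of $|\cO_S(q,T)(-\Gamma)|$, with $T$ general. This system contains $\Gamma'+|\cO_S(q-1,T)|$, and the multiples of $f$ give members not containing $\Gamma'$. So it has finitely many base points, its general member is smooth at each of them, and it is not composed with a pencil. By Bertini's theorem $X$ is smooth and irreducible. The same theorem, applied on $\cH$ first to $S$ and then to $X$, shows that $\cD=\cH|_X$ is integral. Applied to \'etale covers of $S$, it shows that $E=\Pic^0_P=\Pic^0_S$ embeds in $\Pic^0_X$. These are open conditions, so we can make all choices over $\Qbar$.

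We obtain an abelian family of degree $H\cdot X=qs-r=d$ for which $\iota$ is the inclusion. Adjunction gives $2g-2=(qs-2r)(q+s-2)+r(r-1)$, so $g=G(d,s)$ by \eqref{eq:extremal}. If $X$ lay on a surface $S'$ of degree less than $s$, we would have $d\le H\cdot S\cdot S'\le s(s-1)$.
\end{proof}

The curves just constructed are degree $d$ covers of $E$ under the sum map. To obtain $d$-minimal curves we change the class of $X$. We use three known results.
\begin{itemize}
\item A very general member $S$ of a very ample system on a smooth threefold $P$ has $\Pic S=\Pic P$, provided $h^{2,0}(S)>h^{2,0}(P)$ \cite{Moishezon}.
\item For a very general hyperplane section $X$ of a smooth surface $S$, the quotient $\Pic^0_X/\Pic^0_S$ is simple or zero \cite{CvdG}.
\item A smooth projective family over $\Qbar$ has a $\Qbar$-fiber with the same N\'eron--Severi group as the geometric generic fiber. The same holds for endomorphism rings in a family of abelian varieties \cite{Andre,Noot,MP}.
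\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:geometric}(3)]
We have $h^{2,0}(P)=0$, and $K_P+sH\equiv(s-3)H+F$ is effective. So we can choose a smooth $S\in|sH|$ over $\Qbar$ with $\Pic S=\Pic P$. For large $q$, choose a smooth curve $X\subset S$ over $\Qbar$ of class $(q+1)H-F$ with $\Pic^0_X/E$ simple. Choosing both in suitable open sets, we get as above an abelian family $D_t=H_t\cap X$ of degree $d=qs$ that lies on no surface of degree less than $s$. Since $K_X\equiv(q+s-2)H$, the genus is $G(d,s)$.

Consider a one-parameter family of reduced divisors on $X$, without fixed points, of degree $0<d'\le d$, whose classes lie in one translate of $E$. We claim that its general member $D'$ is one of the $D_t$.

The derivative of the class of $D'$ lies in $H^1(\cO_S)\subset H^1(\cO_X)$, so it annihilates the image of $H^0(K_S+X)$ in $H^0(K_X)$. Every point of $D'$ moves. Hence a section of $K_S+X$ vanishing at all but one point of $D'$ vanishes at the last. Also $X^2=s(q^2-1)>4d'$. Serre's construction and Bogomolov's inequality, as in \cite{Reider}, now give an effective divisor $C\supset D'$ on $S$ with
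\[C\cdot(X-C)\le d',\qquad (X-2C)\cdot H>0.\]
Then $(X-2C)^2\ge s(q^2-4q-1)$, and the Hodge index theorem gives $(X-2C)\cdot H>s(q-4)$. So $C\cdot H<2s$. All degrees on $S$ are multiples of $s$, so $C\equiv\alpha H+(1-\alpha)F$ for an integer $\alpha$, and
\[C\cdot(X-C)=s(q+1-3\alpha+\alpha^2).\]
It follows that $\alpha\in\{1,2\}$ and $d'\ge d-s$. A line bundle of negative degree on the fibers of $P\to E$ has $H^1=0$. Since $\alpha<s$, the curve $C$ is therefore cut out by a divisor on $P$. The class $2H-F$ is not effective, as it has degree $6-9$ on a general orbit of the translation action of $E$. So $C=H_t\cap S$ and $D'\le D_t$ for some $t$.

The point $t$ varies with $D'$. Thus $D_t-D'$, if nonzero, is a member of a family of the same kind, of degree at most $s<d-s$. We have just seen that this is impossible, which proves the claim.

The $D_t$ are pairwise inequivalent, so $X$ has no pencil of degree at most $d$. The only nonzero abelian subvariety of $\Pic^0_X$ of dimension at most $d<g-1$ is $E$. So over any number field, $(D_t)$ is the only abelian family of degree at most $d$. Choose a field of definition $k$ with $E(k)$ infinite. By Lemma \ref{lem:ML}, $\min(\delta(X/k))=\min(\wp(X/k))=d$, and case (2) of Theorem \ref{thm:main} fails. In case (1), infinitely many $D_t$, and hence all of them, would be unions of fibers of $\phi$. This is impossible because $\iota$ is injective.
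\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Points of arbitrary degree}

\begin{proof}[Proof of Corollary \ref{cor:any}]
By Lemma \ref{lem:ML} it suffices to consider one primitive abelian family. Let $s_1$ be the largest integer with $s_1(s_1-1)<d$. Then $|\sqrt d-s_1|<1$, so
\[G(d,s_1)\le d^{3/2}+\frac{d(\sqrt d-s_1)^2}{2s_1}-d+1\le d^{3/2}<g.\]
By Theorem \ref{thm:geometric}(1) the family lies on a surface of degree less than $s_1$. If $s$ is the least such degree, then $s^2<d$, and the same theorem gives $g\le G(d,s)\le d^2/(2s)+ds/2\le d^2/s$.
\end{proof}

\subsection{Surfaces of degree one and two}
Let $A$ be an elliptic curve of positive rank, and let $F$ be the class of a fiber of $\Sym^2A\to A$. A \defi{Debarre--Fahlaoui curve} is a geometrically integral curve on $\Sym^2A$ of class $(d+\nu)H-\nu F$ with $1\le\nu\le d$ \cite[Definition 5.1]{KV}.

\begin{lemma}\label{lem:small}
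Suppose a primitive abelian family of degree $d$ on $X$ lies on a surface $S$.
\begin{enumerate}
\item If $S$ has degree $1$, then $\dim A=1$ and $S=P=\Sym^2A$. If moreover $A(k)$ is infinite and $X$ is $d$-minimal, then $\iota(X)$ is a Debarre--Fahlaoui curve.
\item If $S$ has degree $2$, then it is birationally abelian, bielliptic, or ruled over a curve of genus $1$ or $2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $x\mapsto[\Theta_x]$ induces the dual of the embedding $A\to\Pic^0_X$. So the image of $S$ in $\Pic_A$ is not contained in a translate of a proper abelian subvariety.

(1) For general $(a,b)$ the intersection $S\cap H_a\cap H_b$ is a single point $z(a,b)$. The rational map $z\colon A\times A\dashrightarrow S$ is dominant and symmetric. Its composition with $S\to\Pic_A$ is therefore a translate of $(a,b)\mapsto\varphi(a+b)$ for an isogeny $\varphi$. For fixed $a$ the point $z(a,b)$ moves on a curve, so $\dim A=1$.

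Let $K$ be the group of those $\epsilon\in\ker\varphi$ for which $z(a+\epsilon,b)=z(a,b)$ identically. Take $(a,b)$ generic, and let $c$ be a point of the reduced divisor $z(a,b)$. It is not constant, so one of the pairs $(c,b)$, $(a,c)$ is generic. In the first case $z(c,b)=z(a,b)$, which gives $c-a\in K$; in the second, $c-b\in K$. Hence $z(a,b)=(a+K)\cup(b+K)$. Every $\Theta_x$ is then invariant under $K$, so $D_{a+\epsilon}=D_a$ for $\epsilon\in K$, and $K=0$. Thus $P=\Sym^2A$.

Since $H\cdot\iota(X)=d$, the class of $\iota(X)$ is $(d+\nu)H-\nu F$ for some $\nu$. The class $2H-F$ is nef, so $\nu\le d$. The map $X\to A$ is nonconstant of degree $d+\nu$, and $d$-minimality forces $\nu\ge1$.

(2) Let $\Gamma\subset P$ be a reduced curve of degree at most $2$. By Corollary \ref{cor:macaulay}(3), a general $\Gamma\cap H_b$ imposes independent conditions on $R_j$ for $j\ge2$. As in Lemma \ref{lem:curve}, this gives $H^1(\Gamma,\cO(1,T))=0$ for general $T$. That line bundle has a nonzero section, so $\chi(\cO_\Gamma)\ge-1$.

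On a resolution $\widetilde S$ of $S$, the pullback of a general $H_a$ is a partial normalization of such a curve. Adjunction gives $H^2+K_{\widetilde S}\cdot H\le2$, so $K_{\widetilde S}\cdot H\le0$. As $H$ is big and nef, $\widetilde S$ has Kodaira dimension at most $0$. It is irregular, hence birationally abelian, bielliptic, or ruled over a curve of positive genus. In the last case a component of $S\cap H_a$ dominates the base, which therefore has genus at most $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
We have $G(d,2)=\lfloor d^2/4\rfloor+1$ and $G(d,3)=\lfloor d(d+3)/6\rfloor+1$. So (1) follows from Lemma \ref{lem:small} and Theorem \ref{thm:main} with $s=2,3$.

For (2), extend $k$ so that $\min(\delta(X/k))=d$. If $X$ is not $d$-minimal, it covers a curve $Y$ with $\min(\wp(Y/k))=d/\deg\phi\le3$. Then $X_\kbar$ is a degree $d$ cover of $\PP^1$ or of an elliptic curve by \cite[Theorem 1.2(3)]{KV}. Suppose $X$ is $d$-minimal. Its geometric gonality is at least $d$, and we may assume it exceeds $d$. Since the gonality is at most $\lfloor(g+3)/2\rfloor$, we get $g\ge2d-1$. Now use Theorem \ref{thm:main} and Lemma \ref{lem:small}, with $G(6,2)=10$, $G(7,2)=13$ and $G(7,3)=12$.
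\end{proof}

\section{Questions and problems}\label{sec:questions}

For $s\ge3$ the bound of Theorem \ref{thm:geometric}(1) is attained in its whole range, but we have found $d$-minimal curves attaining it only when $d$ is a large multiple of $s$.

\begin{question}
For which pairs $(d,s)$ is $G(d,s)$ attained by a $d$-minimal curve whose families lie on no surface of degree less than $s$? In particular, is the case $(d,g)=(7,13)$ needed in Theorem \ref{thm:low}?
\end{question}

Our results give no structure far below genus $d^{3/2}$. Complete intersections of $n$ divisors of equal degree in $\Sym^{n+1}E$ have genus of order $d^{1+1/n}$, which suggests the following.

\begin{question}
For $n\ge3$, is there a constant $c_n$ such that every primitive abelian family with $g>c_nd^{1+1/n}$ lies on a subvariety of $P$ of some dimension $2\le e\le n$ and degree at most $c_nd^e/g^{e-1}$?
\end{question}

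\end{document}
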